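\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Sob}{\mathsf{H}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\setlist[enumerate]{label=\textit{(\roman*)},nosep,leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
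\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Galerkin stability and the Markov property of $P(\phi)_2$ fields]
{On the stability of Galerkin truncations of Dirichlet forms and applications to the Markov property of $P(\phi)_2$ fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{81T08, 60G60, 31C25, 47D07}

\begin{document}

\begin{abstract}
We study infinite-dimensional Dirichlet operators through their Galerkin truncations, and show that the evolution is unique as soon as the truncation errors stay bounded as operators from the form domain into $L^1$. For the $P(\phi)_2$ quantum field theory we derive such a bound from the variational principle. It follows that, for every polynomial bounded from below, every translation-invariant equilibrium state has the Markov property with respect to all half-planes, the vacuum is cyclic for the time-zero fields, and the physical Hamiltonian is the Dirichlet operator of the time-zero measure. We do not assume weak coupling, uniqueness of the phase or a mass gap.
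\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with two questions on the infinite-volume $P(\phi)_2$ models that go back to the 1970s. The first is whether the Euclidean field is a Markov process in time, that is, whether the fields in two complementary half-planes are independent given the field on the line between them. The second is whether the vacuum determines the Hamiltonian through the formula
\begin{equation}\label{eq:araki}
\scalar{F}{HF}=\frac12\int\norm{\nabla F}^2\,\d\nu,
\end{equation}
where $\nu$ is the law of the time-zero field. We answer both in the affirmative, for every polynomial $P$ bounded from below and every translation-invariant state that minimises the free energy, see Theorem~\ref{thm:main}.

The Markov property for half-planes is the basis of E.~Nelson's construction of quantum fields from Euclidean ones~\cite{Nel73}. For a reflection positive state it is equivalent to the cyclicity of the vacuum for the time-zero fields, cf.~\cite{Sim74}. It holds in the presence of a space cutoff, but conditional independence is not preserved by limits, and the Gibbs property does not imply it, as lattice examples show~\cite{Isr86}. The axioms of Osterwalder and Schrader~\cite{OS73} made it possible to construct the models without it. It was later proved for weak trigonometric interactions~\cite{AH79} and for exponential interactions~\cite{Gie83,Zeg84}. The closest earlier work is that of Albeverio, H{\o}egh-Krohn and Zegarli\'nski~\cite{AHZ89}, who treat polynomial interactions by means of the FKG order and obtain the global Markov property of the weakly coupled $\phi^4_2$ model. We refer to~\cite{AZ92} for a review, and to~\cite{BG25} for the $\phi^4_3$ model in finite spatial volume.

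Formula~\eqref{eq:araki} comes from H.~Araki's Hamiltonian formalism~\cite{Ara60}. Albeverio and H{\o}egh-Krohn~\cite{AH77} verified it on cylinder functions for several models. This does not identify the Hamiltonian, since the cylinder functions need not be a form core. The related uniqueness problem is understood when there is a space cutoff~\cite{RZ92}; see~\cite{Ebe99,Sta99} for the general theory. As far as we know, the first question was open for general $P$, and the second was open in infinite volume even at weak coupling.

One step of our proof parallels the way in which Balmaseda, Lonigro and P\'erez-Pardo~\cite{BLP23} pass from finite-dimensional quantum control systems to infinite-dimensional ones. They control solutions in the form norm only, and they measure the difference of two generators as an operator from the form domain into a space larger than the Hilbert space. Operator domains never enter. This suits our problem, in which the form is explicit and the operator domain is unknown. We prove an estimate of this kind for resolvents, with $L^1$ as the larger space, in Theorem~\ref{thm:stability}. The truncation errors of a field theory cannot be expected to vanish, because each truncation has a boundary, but Theorem~\ref{thm:criterion} shows that bounded errors suffice. Uniqueness criteria of a similar kind, stated in terms of conditional expectations of the drift, can be found in~\cite[Chapter~5]{Ebe99}.

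The main new estimate is Proposition~\ref{prop:area}. If the drift inside an interval could not be predicted from the field in and near that interval, discarding the exterior field would lower the kinetic energy without changing the potential energy. In a state of minimal energy the gain can only be a boundary term, and in one space dimension this is bounded.

The plan of the article is the following. Section~\ref{sec:prelim} contains the definitions and the classical facts about $P(\phi)_2$ that we need. In Section~\ref{sec:forms} we prove the stability theorem and apply it to stationary fields on the line. In Section~\ref{sec:qft} we turn to Euclidean fields and prove the main result. Section~\ref{sec:remarks} discusses its scope.

\section{Mathematical Preliminaries}\label{sec:prelim}

Functions are real-valued, and Hilbert spaces are complexified when needed. We write $\norm{\cdot}_p$ for the $L^p$ norm of a random variable, and $\norm{\cdot}$, $\scalar{\cdot}{\cdot}$ for the norm and scalar product of test functions. We put $\langle x\rangle=(1+x^2)^{1/2}$, and $\Sob^s$ denotes the Sobolev space of order $s$ on $\R$.

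\begin{definition}\label{def:gradient}
Let $\cT$ be an inner product space and let $\phi,b\colon\cT\to L^2(\mathbb P)$ be linear maps, where $\mathbb P$ is a probability measure on the $\sigma$-algebra generated by $\phi$. Let $\cC$ be the space of \emph{cylinder functions} $F=f(\phi(h_1),\dots,\phi(h_n))$, with $h_i\in\cT$ and $f\in C_b^\infty(\R^n)$, and put $\nabla F=\sum_i(\partial_if)h_i$. We call $(\mathbb P,\cT,\phi,b)$ a \emph{gradient system with drift $b$} if
\begin{equation}\label{eq:ibp}
\E\scalar{h}{\nabla F}=-2\,\E[F\,b(h)],\qquad F\in\cC,\ h\in\cT.
\end{equation}
Its \emph{Dirichlet operator} is $LF=\frac12\sum_{i,j}\scalar{h_i}{h_j}\partial_i\partial_jf+\sum_ib(h_i)\partial_if$.
\end{definition}

By Eq.~\eqref{eq:ibp}, $\nabla F$ and $LF$ depend only on the class of $F$ in $L^2(\mathbb P)$, and
\[
\cE(F,G):=\tfrac12\E\scalar{\nabla F}{\nabla G}=-\E[G\,LF],\qquad F,G\in\cC.
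\]
Hence $\cE$ is closable. Its closure is a Dirichlet form, cf.~\cite{MR92}, so the associated self-adjoint operator $H\geq0$ extends $-L$ and $\lambda(\lambda+H)^{-1}$ contracts the $L^1$ norm for every $\lambda>0$.

\begin{definition}
The \emph{scale of Hilbert spaces} of a gradient system is $\cH^+\subset L^2(\mathbb P)\subset\cH^-$, where $\cH^+$ and $\cH^-$ are the completions of $\cC$ in the norms
\[
\norm{F}_+=\big(\norm{F}_2^2+\cE(F,F)\big)^{1/2},\qquad
\norm{f}_-=\sup\{\E[fF]:F\in\cC,\ \norm{F}_+\le1\}.
\]
\end{definition}

\begin{remark}\label{rem:product}
The product of two gradient systems, with test space $\cT\oplus\cT'$, is a gradient system. Let $\bL$ be its Dirichlet operator, and let $\bar F$ be the average of a cylinder function $F$ over the second factor. Then $\bar F\in\cC$, $\norm{\bar F}_+\le\norm{F}_+$, and the average of $\bL F$ is $L\bar F$. In particular, a function of the first factor has the same norm $\norm{\cdot}_-$ in both systems.
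\end{remark}

We now describe the model. Fix $m>0$ and a polynomial $P$ bounded from below. Let $\mu_0$, with expectation $\E_0$, be the centred Gaussian measure on $\mathcal S'(\R^2)$ with covariance $(-\Delta+m^2)^{-1}$. Points of $\R^2$ are written $y=(t,x)$. For an open set $\Lambda$, let $\Sigma_\Lambda$ be generated by the $\phi(f)$, $f\in C_c^\infty(\Lambda)$, and put $\cF_t=\Sigma_{(-\infty,t)\times\R}$. Measurability is understood up to null sets. Translations act on random variables by operators $\tau_y$, which carry $\Sigma_\Lambda$ to $\Sigma_{\Lambda+y}$. They are strongly continuous on $L^2$ of any translation-invariant measure.

Let $D=-i\partial_x$ and $\omega=(D^2+m^2)^{1/2}$. Under $\mu_0$ the sharp-time fields $\phi_t(h)=\phi(\delta_t\otimes h)$ form an Ornstein--Uhlenbeck process, that is,
\begin{equation}\label{eq:W}
W_t(h):=\phi_t(h)-\phi_0(h)+\int_0^t\phi_{t'}(\omega h)\,\d t'
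\end{equation}
has the increments of a cylindrical $\cF_t$-Brownian motion on $L^2(\R)$. The law $\nu_0$ of $\phi_0$ has covariance $(2\omega)^{-1}$. It is a gradient system with test space $\Sob^1$, equipped with the scalar product of $L^2(\R)$, and drift $-\phi(\omega h)$. The free Hamiltonian is $H_0=\d\Gamma(\omega)$ on $L^2(\nu_0)$. With Wick ordering relative to $\mu_0$ and $\nu_0$, put
\[
U(g)=\int g(y)\,{:}P(\phi(y)){:}\,\d y,\qquad U_\Lambda=U(1_\Lambda),\qquad
V_l=\int_{-l/2}^{l/2}{:}P(\phi(x)){:}\,\d x .
\]
The next theorem collects the classical facts about these objects that we use.

\begin{theorem}[\cite{Gue72,GRS75,Sim74,GJ87}]\label{thm:facts}
\leavevmode
\begin{enumerate}
\item Let $0\le g\le1$ vanish outside an open set $\Lambda$ and outside a union of $N$ unit lattice squares. Then $U(g)\in L^2(\mu_0)$ is $\Sigma_\Lambda$-measurable, and $\log\E_0e^{-\lambda U(g)}\le C_\lambda N$ for every $\lambda>0$.
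\item $V_l$ and $e^{-V_l}$ belong to $L^p(\nu_0)$ for all $p<\infty$, and $V_l$ depends only on the field in any neighbourhood of $[-l/2,l/2]$. Moreover, $U_{(0,1)\times(-l/2,l/2)}=\int_0^1V_l(\phi_t)\,\d t$.
\item The pressure $\alpha=\lim|\Lambda|^{-1}\log\E_0e^{-U_\Lambda}$ exists along growing squares. The operator $H_0+V_l$ is essentially self-adjoint on the intersection of the domains, and $H_0+V_l\ge-\alpha l$ for every $l$.
\end{enumerate}
\end{theorem}

The last inequality follows from F.~Guerra's theorem that $-l^{-1}\inf\operatorname{spec}(H_0+V_l)$ increases to $\alpha$. By \textit{(ii)} and the logarithmic Sobolev inequality~\cite{Gro75}, the negative part of $V_l$ is infinitesimally form bounded with respect to $H_0$. The form sum is therefore the closure of $H_0+V_l$, and every unit vector $\psi$ in the form domain of $H_0$ satisfies
\begin{equation}\label{eq:guerra}
\norm{H_0^{1/2}\psi}_2^2+\int V_l\,\psi^2\,\d\nu_0\ge-\alpha l .
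\end{equation}

For a probability measure $\mu$ on $\mathcal S'(\R^2)$, let $S_\Lambda(\mu)\in[0,\infty]$ be its relative entropy with respect to $\mu_0$ on $\Sigma_\Lambda$. It is the smallest constant such that
\begin{equation}\label{eq:entropy}
\E_\mu X\le S_\Lambda(\mu)+\log\E_0e^X
\end{equation}
for all bounded $\Sigma_\Lambda$-measurable $X$, and the inequality extends to unbounded $X$ by truncation. In particular, the negative part of $U_\Lambda$ is $\mu$-integrable when $S_\Lambda(\mu)<\infty$.

\begin{definition}\label{def:equilibrium}
Let $\mu$ be translation invariant. Its \emph{entropy density} and, when this is finite, its \emph{energy density} are
\[
s(\mu)=\liminf_{|Q|\to\infty}\frac{S_Q(\mu)}{|Q|},\qquad
u(\mu)=\sup_\Lambda\frac{\E_\mu U_\Lambda}{|\Lambda|},
\]
where $Q$ runs over squares and $\Lambda$ over rectangles, of any orientation. We call $\mu$ an \emph{equilibrium state} if $s(\mu)+u(\mu)\le-\alpha$.
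\end{definition}

This is the Gibbs variational principle of~\cite{GRS75}, in a form that needs no further regularity and is invariant under the Euclidean group. If the local densities of $\mu$ lie in $L^p(\mu_0)$ for some $p>1$, the quotient defining $u(\mu)$ does not depend on $\Lambda$. The variational equality was verified by Fr\"ohlich and Simon~\cite{FS77} for the pure phases they construct. We will see independently that $s+u\ge-\alpha$ always holds (Proposition~\ref{prop:timezero}) and that equilibrium states exist for every $P$ (Proposition~\ref{prop:existence}).

\begin{remark}\label{rem:sharp}
Let $s(\mu)<\infty$. Then $S_\Lambda(\mu)<\infty$ for all bounded $\Lambda$, and Eq.~\eqref{eq:entropy} gives
$\E_\mu\phi(f)^2\le4(S_\Lambda(\mu)+1)\E_0\phi(f)^2$ for $f\in C_c^\infty(\Lambda)$.
Thus the sharp-time fields exist in $L^2(\mu)$, and $\norm{\phi_t(h)}_2\le C\norm{h}$ for $h$ supported in a unit interval. Summing over such intervals,
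\begin{equation}\label{eq:second}
\norm{\phi_t(h)}_2\le C\norm{\langle x\rangle h}.
\end{equation}
Hence $\phi_0$ has a law $\nu$ on $\mathcal S'(\R)$, and Eq.~\eqref{eq:W} makes sense under $\mu$. The $\sigma$-algebra $\cF_t$ is generated by the $\phi_{t'}$ with $t'\le t$. We write $\Sigma_0$ for the one generated by $\phi_0$.
\end{remark}

\section{Dirichlet forms and their truncations}\label{sec:forms}

\subsection{Stability}

In this subsection we work with an arbitrary gradient system.

\begin{definition}
Let $E\subset\cT$ be a finite-dimensional subspace. Let $\cC_E$ consist of the cylinder functions with $h_i\in E$, and let $\Pi_E$ be the conditional expectation given $\phi|_E$. The \emph{Galerkin truncation} of $L$ is $L_E=\Pi_EL$ on $\cC_E$, and its \emph{error} is
\[
\delta(E)=\sup\{\norm{(L-L_E)F}_1:F\in\cC_E,\ \norm{F}_+\le1\}.
\]
\end{definition}

\begin{theorem}\label{thm:stability}
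Let $\lambda\ge1$, $f\in\cC_E$ and $\epsilon>0$. There is $F\in\cC_E$ such that
\[
\norm{F}_+\le\norm{f}_-+\epsilon,\qquad
\norm{(\lambda-L)F-f}_1\le\delta(E)\norm{f}_-+\epsilon .
\]
\end{theorem}

\begin{proof}
Choose an orthonormal basis $e_1,\dots,e_n$ of $E$ and use the $\phi(e_i)$ as coordinates. Then $L_E=\frac12\Delta+\beta\cdot\nabla$, where $\beta_i=\Pi_Eb(e_i)$ is square integrable. In particular $\delta(E)<\infty$. Given $\epsilon'>0$, take $\beta'\in C_c^\infty(\R^n;\R^n)$ with $2\,\E|\beta-\beta'|^2\le\epsilon'^2$. The equation
\[
(\lambda-\tfrac12\Delta-\beta'\cdot\nabla)F=f
\]
on $\R^n$ has a solution with $\sup|F|\le\sup|f|$, and $F\in C_b^\infty(\R^n)$ by the interior Schauder estimates. It satisfies $(\lambda-L_E)F=f+r$, where $r=(\beta'-\beta)\cdot\nabla F$ and $\norm{r}_1\le\epsilon'\norm{F}_+$. Therefore
\[
\norm{F}_+^2\le\E[F(\lambda-L_E)F]\le\norm{F}_+\big(\norm{f}_-+\epsilon'\sup|f|\big).
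\]
Moreover, $(\lambda-L)F-f=(L_E-L)F+r$ has $L^1$ norm at most $(\delta(E)+\epsilon')\norm{F}_+$. Both claims follow for small $\epsilon'$.
\end{proof}

\begin{remark}
If $H_1,H_2$ are self-adjoint extensions of $-L$ that generate sub-Markovian semigroups, the theorem gives
\[
\norm{(\lambda+H_1)^{-1}f-(\lambda+H_2)^{-1}f}_1\le2\lambda^{-1}\delta(E)\norm{f}_-,\qquad f\in\cC_E .
\]
This is the counterpart of \cite[Lemma~3.6 and Theorem~3.10]{BLP23}. The presence of the weak norm $\norm{f}_-$ on the right is what allows us to work with errors that do not tend to zero.
\end{remark}

\begin{theorem}\label{thm:criterion}
Consider a gradient system and its product with an auxiliary one. Suppose that there is $M<\infty$ such that every $f\in\cC$ is the $L^2$ limit of functions $f_n\in\cC_{E_n}$, where $E_n\subset\cT\oplus\cT'$ and $\delta(E_n)\le M$ in the product system. Then $(\lambda-L)\cC$ is dense in $L^1(\mathbb P)$ for every $\lambda\ge1$.
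\end{theorem}

\begin{proof}
Let $\Psi\in L^\infty(\mathbb P)$ annihilate $(\lambda-L)\cC$. By Remark~\ref{rem:product} it also annihilates the range of $\lambda-\bL$. Theorem~\ref{thm:stability}, applied to the product, gives $|\E[\Psi f_n]|\le M\norm{\Psi}_\infty\norm{f_n}_-$. Passing to the limit,
\[
|\E[\Psi f]|\le M\norm{\Psi}_\infty\norm{f}_-,\qquad f\in\cC .
\]
Since $\cH^+$ is the dual of $\cH^-$, this means that $\Psi\in\cH^+$. The assumption on $\Psi$ now reads $\lambda\E[\Psi F]+\cE(\Psi,F)=0$ for $F\in\cC$. Letting $F\to\Psi$ in $\cH^+$ we obtain $\Psi=0$.
\end{proof}

\subsection{Stationary fields of minimal energy}

From now on $\cT=\{h:\langle x\rangle h\in\Sob^1\}$. Its scalar product, in the sense of Definition~\ref{def:gradient}, is that of $L^2(\R)$, while convergence in $\cT$ refers to the norm $\norm{\langle x\rangle h}_{\Sob^1}$. Let $\cC_0\subset\cC$ consist of the cylinder functions with $h_i\in C_c^\infty(\R)$.

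\begin{assumption}\label{ass}
Let $\nu$ be a translation-invariant probability measure on $\mathcal S'(\R)$ such that:
\begin{enumerate}[label=\textit{(A\arabic*)}]
\item\label{A1} $\norm{\phi(h)}_2\le C\norm{\langle x\rangle h}$.
\item\label{A2} There is $v\in L^2(\nu)$ such that Eq.~\eqref{eq:ibp} holds for $F\in\cC_0$ and $h\in C_c^\infty(\R)$ with
\[
b(h)=-\phi(\omega h)+\int h(x)v(x)\,\d x,\qquad v(x):=\tau_xv .
\]
\item\label{A3} $\nu$ is locally absolutely continuous with respect to $\nu_0$, and there is $u\in\R$ such that $V_l\in L^1(\nu)$ and $\E_\nu V_l\le ul$ for all $l$.
\end{enumerate}
We call $\kappa=\frac12\norm{v}_2^2+u+\alpha$ the \emph{excess energy}.
\end{assumption}

\begin{remark}\label{rem:core}
As $[x,\omega]$ is bounded, $\phi$ and $b$ are continuous from $\cT$ to $L^2(\nu)$. Approximating test functions, we see that $(\nu,\cT,\phi,b)$ is a gradient system and that $\cC_0$ is dense in $\cC$ for the norm $\norm{F}_++\norm{LF}_1$.
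\end{remark}

The auxiliary system will be an independent field $\eta$ with law $\nu_0$. The product has field $\Phi=(\phi,\eta)$, test space $\cT\oplus\Sob^1$ and drift
\[
\bb(\bg)=-\Phi(\omega\bg)+\int\bg\cdot\bv\,\d x,\qquad\bv(x)=(v(x),0).
\]
Fix a smooth function $\vartheta_0$ that vanishes on $(-\infty,1]$ and equals $\pi/2$ on $[2,\infty)$. For $l\ge1$ put
\[
\vartheta(x)=\vartheta_0(|x|-l/2),\qquad\be=(\cos\vartheta,\sin\vartheta),\qquad\bn=(-\sin\vartheta,\cos\vartheta),
\]
and define the \emph{localised field}
\[
Y(h)=\Phi(h\be)=\phi(h\cos\vartheta)+\eta(h\sin\vartheta).
\]
This is a bounded map from $L^2(\R)$ to $L^2(\nu\otimes\nu_0)$, and $Y=\phi$ on a neighbourhood of $[-l/2,l/2]$. It plays the role of the partitions of unity in Fock space used in~\cite{DG00}. We denote by $\cY$ the $\sigma$-algebra generated by $Y$. In the rest of this section the constants $C$ do not depend on $l$.

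The commutator $[\omega,\be]$ has order zero, and the fields are not locally square integrable. We cancel its leading part by means of the operator
\[
K\bg=\vartheta'\,q(D)(\bn\cdot\bg),\qquad q(k)=\frac{-ik}{k^2+m^2}.
\]
Its adjoint $K^*h=-\bn\,q(D)(\vartheta'h)$ satisfies
\begin{equation}\label{eq:K}
\be\cdot K^*h=0,\qquad\norm{K^*h}_{\Sob^1}\le C\norm{h}.
\end{equation}
For $h\in\Sob^1$ we have $\langle x\rangle K^*h\in\Sob^2$. Thus $h\be$, $K^*h$ and $\omega K^*h$ belong to $\cT\oplus\Sob^1$, and they depend continuously on $h$.

\begin{lemma}\label{lem:local}
There are $L^2(\R)$-valued random variables $Z$ and $K\bv$ such that, for $h\in\Sob^1$,
\begin{equation}\label{eq:Z}
\bb(h\be+K^*h)=-Y(\omega h)+\scalar{Z}{h},\qquad
\int K^*h\cdot\bv\,\d x=\scalar{K\bv}{h}.
\end{equation}
They satisfy $\E\norm{Z}^2\le l\norm{v}_2^2+C$ and $\E\norm{K\bv}^2\le C$.
\end{lemma}

\begin{proof}
Let $g$ be a function with $g'\in C_c^\infty(\R)$, and let $a$ satisfy $|a^{(j)}(k)|\le C_j\langle k\rangle^{n-j}$ for all $j$. The left symbol of $[a(D),g]$ is
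\[
\frac1{2\pi}\int e^{ipx}\,\frac{a(k+p)-a(k)}{ip}\,\widehat{g'}(p)\,\d p=-ig'(x)a'(k)+\sigma(x,k),
\]
where
\[
\sigma(x,k)=\frac1{2\pi i}\int e^{ipx}p\,\widehat{g'}(p)\int_0^1(1-c)\,a''(k+cp)\,\d c\,\d p .
\]
Two integrations by parts in $p$ and Peetre's inequality give $|\sigma|+|\partial_k\sigma|\le C\langle k\rangle^{n-2}\langle x\rangle^{-2}$.

Each component of $\be$ and $\bn$ is a sum of two fixed functions of this type, translated by $\pm l/2$. Define $B\bg=\omega(\be\cdot\bg)-\be\cdot\omega\bg-K\omega\bg$. As row vectors of operators,
\[
K=\vartheta'\bn\,q(D)+\vartheta'[q(D),\bn],\qquad
B=[\omega,\be]-\vartheta'\bn\,q(D)\omega-\vartheta'[q(D),\bn]\omega .
\]
Since $\be'=\vartheta'\bn$ and $q(k)\omega(k)=-i\omega'(k)$, the second term of $B$ cancels the leading part of the first. Hence the symbols of $B$ and $K$, and their first derivatives in $k$, are bounded by $C\langle k\rangle^{-1}\rho(x)$, where
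\[
\rho(x)=\langle x-l/2\rangle^{-2}+\langle x+l/2\rangle^{-2}.
\]
By Plancherel's theorem the kernels $B_x=B(x,\cdot)$ and $K_x=K(x,\cdot)$ satisfy
\[
\norm{\langle\cdot-x\rangle B_x}+\norm{\langle\cdot-x\rangle K_x}\le C\rho(x).
\]
Put $(B\Phi)(x)=\Phi(B_x)$ and $(K\bv)(x)=\int K_x\cdot\bv$. By~\ref{A1} and translation invariance, both random variables have norm at most $C\rho(x)$ in $L^2(\nu\otimes\nu_0)$. Let
\[
Z=v\cos\vartheta+B\Phi+K\bv .
\]
Then $\E\norm{Z}^2\le\int(\norm{v}_2|\cos\vartheta|+C\rho)^2\,\d x\le l\norm{v}_2^2+C$, and $\E\norm{K\bv}^2\le C$. For $h\in C_c^\infty(\R)$, Eq.~\eqref{eq:Z} follows from Fubini's theorem and the identity $\omega(h\be+K^*h)=(\omega h)\be-B^*h$. It extends to $h\in\Sob^1$ by continuity.
\end{proof}

The next lemma controls the drift in the directions $K^*h$ that we have added.

\begin{lemma}\label{lem:transversal}
Let $e_1,\dots,e_n\in\Sob^1$ be orthonormal in $L^2(\R)$, and let $f_1,\dots,f_n$ be $C_b^\infty$ functions of $Y(e_1),\dots,Y(e_n)$. Then, with $C$ independent of all these data,
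\[
\Big\Vert\sum_if_i\,\bb(K^*e_i)\Big\Vert_1\le C\gamma,\qquad\gamma:=\Big(\E\sum_if_i^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $\gamma>0$. Put $\bk_i=K^*e_i$, $g=\sum_if_ie_i$ and $X=\sum_if_i\Phi(\omega\bk_i)$. The sum to be estimated is $-X+\scalar{K\bv}{g}$, and $\norm{\scalar{K\bv}{g}}_1\le C\gamma$ by Lemma~\ref{lem:local}.

By Eq.~\eqref{eq:K} the $f_j$ have zero derivative in the directions $\bk_i$. The function $f_i\tanh(X/\gamma)$ is therefore bounded and has a bounded derivative in the direction $\bk_i$. Eq.~\eqref{eq:ibp} applies to it, as one sees by inserting a smooth cutoff in the variables $\Phi(\omega\bk_j)$ and removing it. Summing over $i$,
\[
2\,\E\big[(X-\scalar{K\bv}{g})\tanh(X/\gamma)\big]
=\gamma^{-1}\E\big[\tanh'(X/\gamma)\scalar{K^*g}{\omega K^*g}\big]\le C\gamma,
\]
where we have used Eq.~\eqref{eq:K} again. Since $|X|\le X\tanh(X/\gamma)+\gamma$, we get $\norm{X}_1\le C\gamma$.
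\end{proof}

We now show that the law of $Y$ is given by a vector in Fock space. The argument for absolute continuity is that of Bogachev and R\"ockner~\cite{BR95}.

\begin{lemma}\label{lem:trial}
Let $\bar Z=\E[Z\,|\,\cY]$. The law of $Y$ is $\psi^2\nu_0$, where $\psi$ is in the form domain of $H_0$ and $\norm{H_0^{1/2}\psi}_2^2=\frac12\E\norm{\bar Z}^2$.
\end{lemma}

\begin{proof}
Let $(g_i)$ be the Hermite basis of $L^2(\R)$, and put
\[
\xi_i=Y((2\omega)^{1/2}g_i),\qquad h_i=(2\omega)^{-1/2}g_i,\qquad\gamma_i=2\scalar{\bar Z}{h_i}.
\]
The $\xi_i$ generate $\cY$, and the same coordinates are independent standard Gaussians under $\nu_0$. By Eq.~\eqref{eq:K}, the derivative of $\xi_j$ in the direction $h_i\be+K^*h_i$ is $\delta_{ij}$. Thus Eqs.~\eqref{eq:ibp} and~\eqref{eq:Z} give
\[
\E\,\partial_if(\xi_1,\dots,\xi_n)=\E[f(\xi_1,\dots,\xi_n)(\xi_i-\gamma_i)],\qquad i\le n .
\]
The distributional derivatives of the law of $(\xi_1,\dots,\xi_n)$ are finite measures, so this law has a density $p_n$ with respect to the standard Gaussian measure. Moreover, $\partial_ip_n=p_n\E[\gamma_i\,|\,\xi_1,\dots,\xi_n]$. As $\sum_i\E\gamma_i^2\le\frac2m\E\norm{\bar Z}^2$, the functions $\sqrt{p_n}$ are bounded in the Gaussian Sobolev space of order one.

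By the logarithmic Sobolev inequality the martingale $(p_n)$ is uniformly integrable. It converges in $L^1(\nu_0)$ to the density $\psi^2$ of the law of $Y$, and $\sqrt{p_n}\to\psi$ strongly in $L^2(\nu_0)$ and weakly in the Sobolev space. Now $\partial_ip_n=2\sqrt{p_n}\,\partial_i\sqrt{p_n}$ is the $\nu_0$-conditional expectation of $\gamma_i\psi^2$ given $\xi_1,\dots,\xi_n$. In the limit, $2\psi\,\partial_i\psi=\gamma_i\psi^2$. Since $\partial_i\psi=0$ almost everywhere on $\{\psi=0\}$, we obtain
\[
\sum_i(\partial_i\psi)g_i=\psi\,(2\omega)^{-1/2}\bar Z .
\]
The quadratic form of $\d\Gamma(\omega)$ is $\int\norm{\omega^{1/2}\sum_i(\partial_i\psi)g_i}^2\,\d\nu_0$, with the maximal domain. This proves the claim.
\end{proof}

\begin{proposition}\label{prop:area}
Under Assumption~\ref{ass},
\[
\E\norm{Z-\bar Z}^2\le2\kappa l+C,\qquad l\ge1 .
\]
In particular, $\kappa\ge0$.
\end{proposition}

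\begin{proof}
Since $Y=\phi$ near $[-l/2,l/2]$, we have $\int V_l\psi^2\,\d\nu_0=\E_\nu V_l\le ul$. Lemma~\ref{lem:trial} and Eq.~\eqref{eq:guerra} give $\E\norm{\bar Z}^2\ge-2(\alpha+u)l$. By Lemma~\ref{lem:local},
\[
\E\norm{Z-\bar Z}^2=\E\norm{Z}^2-\E\norm{\bar Z}^2\le l\big(\norm{v}_2^2+2u+2\alpha\big)+C.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:L1}
Let $\nu$ satisfy Assumption~\ref{ass} with $\kappa=0$. Then $(\lambda-L)\cC_0$ is dense in $L^1(\nu)$ for every $\lambda\ge1$.
\end{theorem}

\begin{proof}
By the Weyl--von Neumann theorem \cite[Theorem~X.2.1]{Kat95}, whose proof applies to real Hilbert spaces, there are an orthonormal basis $(e_i)\subset\Sob^1$ of $L^2(\R)$, numbers $\omega_i$ and a Hilbert--Schmidt operator $T$ with $\omega e_i=\omega_ie_i+Te_i$. Fix $l$. The series $TY:=\sum_iY(Te_i)e_i$ defines a square integrable, $\cY$-measurable random element of $L^2(\R)$. Put $\zeta=Z-TY$.

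Let $E_n$ be spanned by the orthonormal vectors $e_1\be,\dots,e_n\be$. For $F=f(Y(e_1),\dots,Y(e_n))$, Eq.~\eqref{eq:Z} gives
\[
\bL F=\Big(\tfrac12\Delta f-\sum_i\omega_iY(e_i)\partial_if\Big)+\sum_i\scalar{\zeta}{e_i}\partial_if-\sum_i\bb(K^*e_i)\partial_if .
\]
The first term is annihilated by $1-\Pi_{E_n}$. We estimate the second by the Cauchy--Schwarz inequality and the third by Lemma~\ref{lem:transversal}. Since $\E|\nabla f|^2\le2\norm{F}_+^2$, we obtain
\[
\delta(E_n)\le\big(2\,\E\norm{\zeta-\Pi_{E_n}\zeta}^2\big)^{1/2}+C .
\]
By martingale convergence, $\zeta-\Pi_{E_n}\zeta\to\zeta-\E[\zeta\,|\,\cY]=Z-\bar Z$ in mean square. Proposition~\ref{prop:area} shows that $\delta(E_n)\le M$ for all $n\ge n(l)$, with $M$ independent of $l$.

Any $f\in\cC_0$ is $\cY$-measurable for large $l$, so it is an $L^2$ limit of elements of $\cC_{E_n}$. As $\cC_0$ is dense in $\cC$, the hypothesis of Theorem~\ref{thm:criterion} holds. We conclude by Remark~\ref{rem:core}.
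\end{proof}

\section{Applications to Quantum Field Theory}\label{sec:qft}

We return to measures on $\mathcal S'(\R^2)$. A field of finite entropy density has a forward and a backward drift, which may depend on the whole past and on the whole future. We will show that in an equilibrium state both depend only on the present. The construction of drifts from entropy, and the duality between them, follow ideas of F\"ollmer and Wakolbinger~\cite{FW86}; see also~\cite{DRZ02} for space-time stationary diffusions on a lattice.

\begin{lemma}\label{lem:drift}
Let $\mu$ be translation invariant with $s(\mu)<\infty$. There is an $\cF_0$-measurable $v^+\in L^2(\mu)$ with $\norm{v^+}_2^2\le2s(\mu)$ such that the processes
\[
M_t(h)=W_t(h)-\int_0^t\!\int h(x)\,\tau_{(t',x)}v^+\,\d x\,\d t',\qquad t\ge0,\ h\in C_c^\infty(\R),
\]
are continuous $\cF_t$-martingales under $\mu$, with covariation $t\scalar{h}{h'}$.
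\end{lemma}

\begin{proof}
Take finitely many $t_i>0$ and $h_i\in C_c^\infty(\R)$. Take also bounded continuous functions $G_i$ of finitely many variables $\phi(f)$, with $f\in C_c^\infty(\{t<0\})$. Put $k_i=1_{(0,t_i)}\otimes h_i$ and
\[
\ell=\sum_i\E_\mu[G_iW_{t_i}(h_i)],\qquad\theta=\sum_i\int k_i(y)\,\tau_{-y}G_i\,\d y .
\]
Notice that $\theta$ is $\cF_0$-measurable. We claim that
\begin{equation}\label{eq:dual}
\ell\le s(\mu)+\tfrac12\E_\mu\theta^2 .
\end{equation}

Let $Q$ be a square of side $r$, and $Q'$ the concentric square of side $r-2\sqrt r$. Define
\[
\Theta(y)=\sum_i\int_{Q'}k_i(y-y')\,\tau_{y'}G_i\,\d y',\qquad
N=\sum_i\int_{Q'}\tau_y\big(G_iW_{t_i}(h_i)\big)\,\d y-\frac12\int\Theta^2\,\d y .
\]
The process $\Theta$ is bounded, adapted and compactly supported. Under $\mu_0$ the first term of $N$ is the stochastic integral $\int\Theta\,\d W$, by the stochastic Fubini theorem. Hence $\E_0e^N=1$. Outside a layer of fixed width around $\partial Q'$ we have $\Theta(y)=1_{Q'}(y)\tau_y\theta$, and therefore
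\[
\E_\mu N=|Q'|\big(\ell-\tfrac12\E_\mu\theta^2\big)+O(r).
\]

Let $N'$ be obtained from $N$ by replacing $\omega h_i$ in Eq.~\eqref{eq:W} with its restriction to $|x|<\sqrt r/2$. For large $r$ it is $\Sigma_Q$-measurable. Since $\omega h_i$ is a Schwartz function, the discarded parts $\tilde h_i$ satisfy $\norm{\langle x\rangle\tilde h_i}=O(r^{-3})$. The difference $|N-N'|$ is at most $Cr^2$ times an average of translates of the $|\phi_0(\tilde h_i)|$. Thus $\E_\mu|N-N'|\to0$ by Eq.~\eqref{eq:second}, and $\E_0e^{|N-N'|/\epsilon}\to1$ for each $\epsilon\in(0,1)$ by Jensen's inequality. H\"older's inequality now gives $\log\E_0e^{(1-\epsilon)N'}\le o(1)$. By Eq.~\eqref{eq:entropy},
\[
(1-\epsilon)\E_\mu N\le S_Q(\mu)+o(1).
\]
We divide by $|Q|$, take the limit along squares realising $s(\mu)$, and let $\epsilon\to0$. This proves Eq.~\eqref{eq:dual}.

Multiplying all the $G_i$ by a constant and optimising, we find $|\ell|\le(2s(\mu))^{1/2}\norm{\theta}_2$. So $\theta\mapsto\ell$ is a well-defined bounded linear functional on a subspace of $L^2(\cF_0,\mu)$. Let $v^+$ be its Riesz representative. For a single triple $(G,t,h)$, the identity $\ell=\E_\mu[v^+\theta]$ says that $\E_\mu[G\,M_t(h)]=0$. The functions $G$ are dense in $L^2(\cF_0,\mu)$, and stationarity gives the martingale property.

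Finally, continuity of $t\mapsto\phi_t(h)$ and the value of its covariations are inherited from $\mu_0$ by local absolute continuity. The remaining terms of $M_t(h)$ are absolutely continuous in $t$.
\end{proof}

\begin{proposition}\label{prop:timezero}
Let $\mu$ be translation invariant with $s(\mu)$ and $u(\mu)$ finite. Then the law $\nu$ of $\phi_0$ satisfies Assumption~\ref{ass} with $u=u(\mu)$, and $s(\mu)+u(\mu)\ge-\alpha$. If $\mu$ is an equilibrium state, then $\kappa=0$ and
\begin{equation}\label{eq:mart}
F(\phi_t)-\int_0^t(LF)(\phi_{t'})\,\d t'
\end{equation}
is an $\cF_t$-martingale for every $F\in\cC_0$.
\end{proposition}

\begin{proof}
Condition~\ref{A1} is Eq.~\eqref{eq:second}. The negative part of $V_l$ is $\nu$-integrable by Eq.~\eqref{eq:entropy}, and the identity in Theorem~\ref{thm:facts}\textit{(ii)} holds $\mu$-almost surely. Tonelli's theorem then gives~\ref{A3}.

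Lemma~\ref{lem:drift}, applied to the time reflection of $\mu$, provides a backward drift $v^-\in L^2(\mu)$ with $\norm{v^-}_2^2\le2s(\mu)$. Put $b^\pm(h)=-\phi_0(\omega h)+\int h(x)\tau_{(0,x)}v^\pm\,\d x$. For $F\in\cC_0$ and $t\downarrow0$, the martingale property and the strong continuity of translations yield
\[
\E_\mu\big[F(\phi_0)(\phi_{\pm t}(h)-\phi_0(h))\big]=t\,\E_\mu[F(\phi_0)b^\pm(h)]+o(t).
\]
By stationarity, the sum of the two left-hand sides is
\[
-\E_\mu\big[(F(\phi_t)-F(\phi_0))(\phi_t(h)-\phi_0(h))\big]=-t\,\E_\nu\scalar{h}{\nabla F}+O(t^{3/2}).
\]
Here we have used It\^o's formula, in which the drift terms are $O(t)$ in $L^2(\mu)$. Conditioning on $\Sigma_0$ commutes with spatial translations, so~\ref{A2} holds with
\[
v(\phi_0)=\E_\mu\big[\tfrac12(v^++v^-)\,\big|\,\Sigma_0\big].
\]
This formula also implies that
\[
\norm{v^+-v}_2^2+\norm{v^--v}_2^2=\norm{v^+}_2^2+\norm{v^-}_2^2-2\norm{v}_2^2\le4s(\mu)-2\norm{v}_2^2 ,
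\]
that is,
\begin{equation}\label{eq:rigid}
\kappa+\tfrac14\norm{v^+-v}_2^2+\tfrac14\norm{v^--v}_2^2\le s(\mu)+u(\mu)+\alpha .
\end{equation}
The three terms on the left are nonnegative, by Proposition~\ref{prop:area}. For an equilibrium state they all vanish. In particular $v^+=v(\phi_0)$, and the last claim follows from Lemma~\ref{lem:drift} and It\^o's formula.
\end{proof}

A solution of a martingale problem need not be a Markov process. The stability results of Section~\ref{sec:forms} supply the uniqueness that closes this gap.

\begin{theorem}\label{thm:main}
Let $m>0$, let $P$ be a polynomial bounded from below, and let $\mu$ be an equilibrium state. Let $\nu$ be the law of the time-zero field, and let $H$ be the self-adjoint operator on $L^2(\nu)$ associated with the closure of the form $\frac12\int\norm{\nabla F}^2\,\d\nu$, $F\in\cC_0$. Then:
\begin{enumerate}
\item $\E_\mu[f(\phi_t)\,|\,\cF_0]=(e^{-tH}f)(\phi_0)$ for all $f\in L^2(\nu)$ and $t\ge0$.
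\item For every straight line in $\R^2$, the fields in the two half-planes that it bounds are conditionally independent given the field on the line.
\item $\mu$ is invariant under the full Euclidean group and is reflection positive. Its Osterwalder--Schrader Hilbert space is $L^2(\nu)$, with vacuum $1$ and Hamiltonian $H$. In particular, the vacuum is cyclic for the operators $e^{i\phi_0(h)}$, and $\cC_0$ is a form core for the physical Hamiltonian.
\item $H$ is the only self-adjoint extension of $-L|_{\cC_0}$ that generates a sub-Markovian semigroup, and $\mu$ is the only equilibrium state with time-zero law $\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\lambda\ge1$ and $f=(\lambda-L)F$ with $F\in\cC_0$. Since~\eqref{eq:mart} is a martingale,
\[
\int_0^\infty e^{-\lambda t}\,\E_\mu[f(\phi_t)\,|\,\cF_0]\,\d t=F(\phi_0)=\big((\lambda+H)^{-1}f\big)(\phi_0).
\]
The first and last expressions are continuous in $f$ for the $L^1$ norms. By Proposition~\ref{prop:timezero} and Theorem~\ref{thm:L1}, they agree for every $f\in L^2(\nu)$. Both sides of \textit{(i)} are continuous in $t$, so \textit{(i)} follows from the uniqueness of Laplace transforms.

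By \textit{(i)} and stationarity, $(\phi_t)$ is a Markov process with symmetric transition operators. Hence \textit{(ii)} holds for the line $t=0$, and $\mu$ is invariant under the reflection $\mathsf R$ in this line. The image of $\mu$ under any Euclidean motion is again an equilibrium state, so both statements hold for every line. Reflections generate the Euclidean group, which proves the invariance in \textit{(iii)}.

Let $G\in L^2(\mu)$ depend on the fields at positive times, and put $JG=\E_\mu[G\,|\,\Sigma_0]\in L^2(\nu)$. As $\mathsf R$ fixes $\phi_0$, \textit{(ii)} gives
\[
\E_\mu[\overline{\mathsf RG}\,G]=\norm{JG}_2^2 .
\]
Thus $\mu$ is reflection positive, and $J$ identifies the Osterwalder--Schrader space with $L^2(\nu)$. By the Markov property and \textit{(i)}, $J\tau_{(t,0)}G=e^{-tH}JG$, so the physical Hamiltonian is $H$. The functions $e^{i\phi(h)}$ are total in $L^2(\nu)$, and this completes \textit{(iii)}.

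If $H'$ is an extension as in \textit{(iv)}, then $(1+H')^{-1}$ and $(1+H)^{-1}$ contract the $L^1$ norm and agree on $(1-L)\cC_0$. By Theorem~\ref{thm:L1} they are equal. Finally, $\nu$ determines $H$, and $\nu$ and $H$ determine $\mu$ through \textit{(i)}.
\end{proof}

As a consequence, the real-time dynamics of the field is a limit of finite-dimensional Schr\"odinger evolutions that are built from the marginals of the vacuum alone.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, let $E_n\subset C_c^\infty(\R)$ be increasing finite-dimensional subspaces whose union is dense in $\cT$. Let $H_n$ be the operator on $\Pi_{E_n}L^2(\nu)$ associated with the closure of $\cE$ on $\cC_{E_n}$. Then $e^{-itH_n}\Pi_{E_n}\to e^{-itH}$ strongly for every $t\in\R$.
\end{corollary}

\begin{proof}
Put $R_n=(1+H_n)^{-1}\Pi_{E_n}$ and $R=(1+H)^{-1}$. Then $R_nf$ is the orthogonal projection of $Rf$ onto the closure of $\cC_{E_n}$ in $\cH^+$. Since $\bigcup_n\cC_{E_n}$ is dense in $\cH^+$, we have $R_n\to R$ strongly. By the continuous functional calculus $e^{-itH_n}R_n\to e^{-itH}R$ strongly. This proves the claim on the range of $R$, which is dense.
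\end{proof}

It remains to show that Theorem~\ref{thm:main} covers the thermodynamic limits of the model. The argument is the usual one in statistical mechanics, cf.~\cite{GRS75}.

\begin{proposition}\label{prop:existence}
Let $\Lambda_n$ and $\Lambda_n'$ be centred squares, parallel to the axes, with sides $r_n\to\infty$ and $r_n-\sqrt{r_n}$. Let $\mu_n$ be probability measures such that
\begin{equation}\label{eq:almost}
S_{\Lambda_n}(\mu_n)+\E_{\mu_n}U_{\Lambda_n}\le-\alpha|\Lambda_n|+o(|\Lambda_n|),
\end{equation}
and define $\bar\mu_n$ by $\E_{\bar\mu_n}G=|\Lambda_n'|^{-1}\int_{\Lambda_n'}\E_{\mu_n}\tau_yG\,\d y$. Then a subsequence of $(\bar\mu_n)$ converges on all bounded local observables, and every such limit is an equilibrium state. This applies, for every $P$, to the cutoff measures $\mu_n=e^{-U_{\Lambda_n}}\mu_0/\E_0e^{-U_{\Lambda_n}}$.
\end{proposition}

\begin{proof}
For the cutoff measures the left-hand side of Eq.~\eqref{eq:almost} is $-\log\E_0e^{-U_{\Lambda_n}}$, which proves the last sentence. In general, put $S_n=S_{\Lambda_n}(\mu_n)$. Eq.~\eqref{eq:entropy} and Theorem~\ref{thm:facts}\textit{(i)} give
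\begin{equation}\label{eq:layer}
-\E_{\mu_n}U(g)\le\epsilon S_n+C_\epsilon N
\end{equation}
whenever $0\le g\le1_{\Lambda_n}$ is supported in $N$ unit squares. The choice $g=1_{\Lambda_n}$, $\epsilon=\frac12$ shows that $S_n=O(|\Lambda_n|)$. Passing to a subsequence, assume that $S_n/|\Lambda_n|\to s_*$.

Let $Q$ be a square of side $r$ parallel to the axes, and let $Q_i$ be finitely many translates of it, arranged on a square grid with gaps $\sqrt r$. There are cutoff functions $0\le\chi_i\le1$ with disjoint supports, equal to one on $Q_i$, with gradients $O(r^{-1/2})$. They satisfy
\[
\sum_i\scalar{\chi_if}{(-\Delta+m^2)\chi_if}\le p\,\scalar{f}{(-\Delta+m^2)f},\qquad p=1+O(r^{-1/2}).
\]
By duality, $\E_0(\sum_i\phi(f_i))^2\le p\sum_i\E_0\phi(f_i)^2$ for $f_i\in C_c^\infty(Q_i)$. For jointly Gaussian families, this covariance bound implies $\E_0\prod_iG_i\le\prod_i(\E_0G_i^p)^{1/p}$ for nonnegative $\Sigma_{Q_i}$-measurable $G_i$, see \cite[Theorem~1]{CDP15}. By the characterisation~\eqref{eq:entropy} of the entropy, $\sum_iS_{Q_i}(\mu_n)\le pS_n$ if all the $Q_i$ lie in $\Lambda_n$. Averaging over the position of the grid and using convexity,
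\[
\limsup_nS_Q(\bar\mu_n)\le p\,(r+\sqrt r)^2s_* .
\]
The local densities of $\bar\mu_n$ are therefore uniformly integrable, and a subsequence of them converges weakly in $L^1(\mu_0)$ on every square. The limits are consistent and translation invariant. By the second moment bound of Remark~\ref{rem:sharp} and Minlos' theorem, they define a measure $\mu$ on $\mathcal S'(\R^2)$. Lower semicontinuity of the entropy gives $s(\mu)\le s_*$.

Let $\Lambda$ be any rectangle and put $g_n=|\Lambda|^{-1}1_\Lambda*1_{\Lambda_n'}$. Then $\E_{\bar\mu_n}U_\Lambda=|\Lambda||\Lambda_n'|^{-1}\E_{\mu_n}U(g_n)$. For large $n$, the function $1_{\Lambda_n}-g_n$ takes values in $[0,1]$ and is supported in $O(r_n^{3/2})$ unit squares. Eqs.~\eqref{eq:almost} and~\eqref{eq:layer} give
\[
\limsup_n\E_{\bar\mu_n}U_\Lambda\le-(\alpha+s_*)|\Lambda| .
\]
The negative part of $U_\Lambda$ has all exponential moments under $\mu_0$, so it is uniformly integrable with respect to the $\bar\mu_n$ by Eq.~\eqref{eq:entropy}. Hence the same upper bound holds for $\E_\mu U_\Lambda$, and $u(\mu)\le-\alpha-s_*$.
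\end{proof}

\section{Final Remarks}\label{sec:remarks}

The proofs of the global Markov property in~\cite{AH79,Gie83,Zeg84,AHZ89} control the dependence of the field on boundary conditions, by means of weak coupling or of correlation inequalities. Theorem~\ref{thm:main} needs neither. It applies at critical points, at phase coexistence, and to mixtures of phases. Euclidean invariance and reflection positivity are conclusions and not hypotheses. Apart from integrability, the proof uses only the locality and Euclidean covariance of the interaction, together with the bound~\eqref{eq:guerra}. We therefore expect it to extend to multicomponent fields and to non-polynomial interactions.

Several questions are not answered here. The Markov property is proved for straight lines, which is the case needed to construct the Hamiltonian, and not for general unbounded curves. States that are not translation invariant are not considered. Theorem~\ref{thm:L1} gives uniqueness in $L^1$ and, through it, the form core property and uniqueness among Markovian extensions; it does not show that $L$ is essentially self-adjoint on $\cC_0$. Finally, Proposition~\ref{prop:area} depends on the boundary of an interval having bounded size. In higher dimensions the truncation errors should grow with the surface area, and Theorem~\ref{thm:criterion} would have to be refined.

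\begin{thebibliography}{AHZ89}

\bibitem[AH77]{AH77} S.~Albeverio and R.~H{\o}egh-Krohn. ``Dirichlet forms and diffusion processes on rigged Hilbert spaces''. Z. Wahrsch. Verw. Gebiete \textbf{40} (1977), 1--57.

\bibitem[AH79]{AH79} S.~Albeverio and R.~H{\o}egh-Krohn. ``Uniqueness and the global Markov property for Euclidean fields. The case of trigonometric interactions''. Commun. Math. Phys. \textbf{68} (1979), 95--128.

\bibitem[AHZ89]{AHZ89} S.~Albeverio, R.~H{\o}egh-Krohn and B.~Zegarli\'nski. ``Uniqueness and global Markov property for Euclidean fields: the case of general polynomial interactions''. Commun. Math. Phys. \textbf{123} (1989), 377--424.

\bibitem[AZ92]{AZ92} S.~Albeverio and B.~Zegarli\'nski. ``Global Markov property in quantum field theory and statistical mechanics: a review on results and problems''. In: \emph{Ideas and Methods in Quantum and Statistical Physics}. Cambridge University Press, 1992.

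\bibitem[Ara60]{Ara60} H.~Araki. ``Hamiltonian formalism and the canonical commutation relations in quantum field theory''. J. Math. Phys. \textbf{1} (1960), 492--504.

\bibitem[BLP23]{BLP23} A.~Balmaseda, D.~Lonigro and J.~M.~P\'erez-Pardo. ``On a sharper bound on the stability of non-autonomous Schr\"odinger equations and applications to quantum control''. arXiv preprint (2023).

\bibitem[BG25]{BG25} N.~Barashkov and T.~S.~Gunaratnam. ``The Markov property for $\varphi^4_3$ on the cylinder''. arXiv preprint (2025).

\bibitem[BR95]{BR95} V.~I.~Bogachev and M.~R\"ockner. ``Regularity of invariant measures on finite and infinite dimensional spaces and applications''. J. Funct. Anal. \textbf{133} (1995), 168--223.

\bibitem[CDP15]{CDP15} W.-K.~Chen, N.~Dafnis and G.~Paouris. ``Improved H\"older and reverse H\"older inequalities for Gaussian random vectors''. Adv. Math. \textbf{280} (2015), 643--689.

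\bibitem[DRZ02]{DRZ02} P.~Dai Pra, S.~R{\oe}lly and H.~Zessin. ``A Gibbs variational principle in space-time for infinite-dimensional diffusions''. Probab. Theory Relat. Fields \textbf{122} (2002), 289--315.

\bibitem[DG00]{DG00} J.~Derezi\'nski and C.~G\'erard. ``Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians''. Commun. Math. Phys. \textbf{213} (2000), 39--125.

\bibitem[Ebe99]{Ebe99} A.~Eberle. \emph{Uniqueness and Non-Uniqueness of Semigroups Generated by Singular Diffusion Operators}. Lecture Notes in Mathematics 1718. Springer, 1999.

\bibitem[FW86]{FW86} H.~F\"ollmer and A.~Wakolbinger. ``Time reversal of infinite-dimensional diffusions''. Stochastic Process. Appl. \textbf{22} (1986), 59--77.

\bibitem[FS77]{FS77} J.~Fr\"ohlich and B.~Simon. ``Pure states for general $P(\phi)_2$ theories: construction, regularity and variational equality''. Ann. of Math. \textbf{105} (1977), 493--526.

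\bibitem[Gie83]{Gie83} R.~Gielerak. ``Verification of the global Markov property in some class of strongly coupled exponential interactions''. J. Math. Phys. \textbf{24} (1983), 347--355.

\bibitem[GJ87]{GJ87} J.~Glimm and A.~Jaffe. \emph{Quantum Physics: A Functional Integral Point of View}. 2nd ed. Springer, 1987.

\bibitem[Gro75]{Gro75} L.~Gross. ``Logarithmic Sobolev inequalities''. Amer. J. Math. \textbf{97} (1975), 1061--1083.

\bibitem[Gue72]{Gue72} F.~Guerra. ``Uniqueness of the vacuum energy density and van Hove phenomenon in the infinite-volume limit for two-dimensional self-coupled Bose fields''. Phys. Rev. Lett. \textbf{28} (1972), 1213--1215.

\bibitem[GRS75]{GRS75} F.~Guerra, L.~Rosen and B.~Simon. ``The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics''. Ann. of Math. \textbf{101} (1975), 111--259.

\bibitem[Isr86]{Isr86} R.~B.~Israel. ``Some examples concerning the global Markov property''. Commun. Math. Phys. \textbf{105} (1986), 669--673.

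\bibitem[Kat95]{Kat95} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1995.

\bibitem[MR92]{MR92} Z.-M.~Ma and M.~R\"ockner. \emph{Introduction to the Theory of (Non-Symmetric) Dirichlet Forms}. Springer, 1992.

\bibitem[Nel73]{Nel73} E.~Nelson. ``Construction of quantum fields from Markoff fields''. J. Funct. Anal. \textbf{12} (1973), 97--112.

\bibitem[OS73]{OS73} K.~Osterwalder and R.~Schrader. ``Axioms for Euclidean Green's functions''. Commun. Math. Phys. \textbf{31} (1973), 83--112.

\bibitem[RZ92]{RZ92} M.~R\"ockner and T.-S.~Zhang. ``Uniqueness of generalized Schr\"odinger operators and applications''. J. Funct. Anal. \textbf{105} (1992), 187--231.

\bibitem[Sim74]{Sim74} B.~Simon. \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}. Princeton University Press, 1974.

\bibitem[Sta99]{Sta99} W.~Stannat. ``(Nonsymmetric) Dirichlet operators on $L^1$: existence, uniqueness and associated Markov processes''. Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{28} (1999), 99--140.

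\bibitem[Zeg84]{Zeg84} B.~Zegarli\'nski. ``Uniqueness and the global Markov property for Euclidean fields: the case of general exponential interaction''. Commun. Math. Phys. \textbf{96} (1984), 195--221.

\end{thebibliography}
\end{document}
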